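\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Mod}{\mathcal M}
\newcommand{\oM}{\overline M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\I}{Im}

\begin{document}

\title{The maximum of the determinant of the Lax-Phillips scattering operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $M$ be a finite volume hyperbolic surface of genus $g$ with $n$ cusps. Up to a topological factor, the regularized determinant of its Lax-Phillips operator is the Selberg zeta value $Z_M'(1)$. We prove a sharp upper bound for $Z_M'(1)$ in genus one. When $n=a^2+ab+b^2$, the bound gives the global maximum on moduli space in closed form, and the maximizers are exactly the quotients of $\CC\setminus\ZZ[e^{\pi i/3}]$ by the ideals of norm $n$. In particular, the number of non-isometric maximizers is unbounded. In every fixed genus we show that $\sup\log Z_M'(1)=(4\zeta'(-1)+\frac13\log6)\,n+O(\log n)$, and that extremal surfaces are hexagonal apart from $O(\log n)$ defects.
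\end{abstract}

\section{Introduction}

\subsection{Extremals of determinants}
On a compact surface, Osgood, Phillips and Sarnak \cite{OPS} proved that constant curvature maximizes the determinant of the Laplacian among the metrics of given area in a conformal class. They also showed that the hexagonal torus is the unique maximizer among flat tori of given area. In genus $g\ge2$ the determinant of the hyperbolic metric tends to zero at the boundary of moduli space \cite{Wol}, so it has a maximum. Sarnak \cite{Sar90,Sar97} proposed to study this function as a height on moduli space, whose extremum should be a distinguished surface.

Finding that surface has proved difficult. Strohmaier and Uski \cite{SU} conjectured on numerical grounds that in genus two it is the Bolza surface. Kalvin \cite{Kal1,Kal2} evaluated the determinant of the Platonic surfaces, the Bolza surface and the Klein quartic, and showed that they are critical points. We know of no published determination of the global maximum on a moduli space of hyperbolic surfaces of positive dimension.

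\subsection{Surfaces with cusps}
Let $\Mod_{g,n}$ be the moduli space of oriented hyperbolic surfaces of genus $g$ with $n\ge1$ unlabelled cusps. For $M\in\Mod_{g,n}$ the Laplacian has continuous spectrum, while the Lax-Phillips operator $B$ has discrete spectrum. Friedman, Jorgenson and Smajlovi\'c \cite{FJS} constructed its regularized determinant and proved that
$$
{\det}^*\left(\tfrac12I-B\right)=C(g,n)\,Z_M'(1),
$$
where $Z_M$ is the Selberg zeta function and $C(g,n)>0$. The same value $Z_M'(1)$ defines the Quillen metric in the local index theorem of Takhtajan and Zograf \cite{TZ} and in the arithmetic Riemann-Roch theorem of Freixas \cite{Fre}. The extremal problem for surfaces with cusps is therefore to maximize $Z_M'(1)$ on $\Mod_{g,n}$.

\subsection{Our results}
Let $\rho=e^{\pi i/3}$ and let $\Lambda=\ZZ[\rho]$ be the hexagonal lattice. A sublattice $L\subset\Lambda$ of index $n$ gives the surface
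$$
M_L=(\CC\setminus\Lambda)/L\in\Mod_{1,n}.
$$
Let $\eta$ be Dedekind's function, and set
$$
\kappa=-4\zeta'(-1)-\tfrac13\log6=0.0644\ldots.
$$

\begin{thm}\label{A}
Let $M\in\Mod_{1,n}$, and let $\tau$ be the modulus of the torus obtained by filling in the cusps. Then
$$
Z_M'(1)\le 2\pi n\,\I(\tau)\,|\eta(\tau)|^4\,e^{-\kappa n}.
$$
Equality holds if and only if $M=M_L$ for a sublattice $L\subset\Lambda$ of index $n$.
\end{thm}

This solves the extremal problem on moduli spaces of arbitrarily large dimension.

\begin{thm}\label{B}
For every $M\in\Mod_{1,n}$,
\begin{equation}\label{max}
Z_M'(1)\le\frac{3\,\Gamma(1/3)^6}{16\pi^3}\;n\,e^{-\kappa n}.
\end{equation}
\begin{enumerate}
\item[(a)] Equality holds if and only if $M=M_L$ for an ideal $L\subset\ZZ[\rho]$ of norm $n$. Hence, if $n=a^2+ab+b^2$ with $a,b\in\ZZ$, the global maximum is attained at exactly $\sum_{d\mid n}\left(\frac{-3}{d}\right)$ points of $\Mod_{1,n}$.
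\item[(b)] For all $n$, the supremum of $Z_M'(1)$ is the right-hand side of \eqref{max} multiplied by $1+O(n^{-1/2})$.
\end{enumerate}
\end{thm}

Thus, in the presence of cusps, the maximum does not single out one surface. There are two non-isometric maximizers for $n=49$. There are $2^{k-1}$ when $n$ is a product of $k\ge1$ distinct primes congruent to $1$ modulo $3$.

The hexagonal lattice governs every other genus as well. Mark the horocycle of length $6$ at each cusp of $M$, and choose a corresponding ideal Delaunay triangulation, with lambda lengths $\lambda_e$ (see \S\ref{seclambda}). Define the \emph{defect}
$$
\dft(M)=\sum_e\min(1,\log^2\lambda_e)+\#\{\text{cusps of degree different from }6\}.
$$
It vanishes exactly for the surfaces $M_L$.

\begin{thm}\label{C}
There are an absolute constant $\delta>0$ and constants $C_g$ such that every $M\in\Mod_{g,n}$ satisfies
\begin{equation}\label{upper}
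\log Z_M'(1)\le-\kappa n+\frac{g+2}{3}\log n-\delta\dft(M)+C_g .
\end{equation}
For every fixed $g\ge0$, as $n\to\infty$,
\begin{equation}\label{rate}
\sup_{M\in\Mod_{g,n}}\log Z_M'(1)=-\kappa n+O_g(\log n).
\end{equation}
Consequently $\dft(M)=O_g(\log n)$ whenever $Z_M'(1)$ is at least half of its supremum.
\end{thm}

We do not identify the exact maximizers outside the cases of Theorem \ref{B}(a), and the problem for compact surfaces is not addressed.

\subsection{Method and related work}
The usual continuation of the Epstein zeta function by theta inversion, known in physics as Ewald summation \cite{Ew}, writes $\log(y|\eta|^4)$ as a rapidly convergent sum over the cusps of the modular group. We form the same sum for an arbitrary Fuchsian group and use it as the conformal factor of a metric on the compactified surface. This gives an exact formula for $\log Z_M'(1)$ (Theorem \ref{exact}). One term is the determinant of a compact surface, which is controlled by \cite{OPS}. The other is a sum over the geodesics joining cusps, and it decays fast enough to be estimated triangle by triangle. Both estimates are equalities for $M_L$.

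The first step is in the spirit of Onsager's smearing of charges \cite{Ons}. The second is in the spirit of short range crystallization proofs such as \cite{Th}. For Euclidean pair interactions, including the Coulomb energy, the optimality of the hexagonal lattice was established recently; see \cite{OAI1,OAI2} and \cite{MS}. Those results are not used here. They do not apply directly, because $Z_M'(1)$ depends on the punctures through the nonlinear Liouville equation. For the systole, the extremality of principal congruence subgroups is due to Schmutz \cite{Schm}.

\subsection{Outline of the paper}
Section 2 fixes notation and states the results which we quote. In section 3 we write down a Polyakov formula for surfaces with cusps and evaluate $Z'_{M_L}(1)$. In section 4 we prove the exact formula, and in section 5 we bound the sum which appears in it. The main theorems are proved in section 6.

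\section{Background material}

\subsection{Basic notation}\label{secnot}
Let $M=\Gamma\backslash\HH\in\Mod_{g,n}$, with $\Gamma\subset\mathrm{PSL}_2(\mathbb R)$ torsion free. We write $h$ for the hyperbolic metric, $dA$ for its area form, and $\Delta=-y^2(\partial_x^2+\partial_y^2)$. The area is $\vol(M)=2\pi(2g-2+n)$, and $\oM$ is the compact surface obtained by filling in the cusps.

At each cusp we use a coordinate $z=x+iy$ in which the stabilizer is generated by $z\mapsto z+6$. Then $e^{\pi iz/3}$ is a local coordinate on $\oM$. For a parabolic fixed point $v$, the corresponding function $y$ on $\HH$ is denoted by $y_v$. By Shimizu's lemma the horoballs $\{y_v>6\}$ are disjoint. For $T\ge6$ let $M_T$ be the complement in $M$ of the regions $y>T$.

If $y_v(z)\le6$, then $\log(6/y_v(z))$ is the distance from $z$ to $\{y_v>6\}$. Since each horoball contains a unit disc touching any given boundary point, comparing areas gives
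\begin{equation}\label{count}
\#\{v:\epsilon\le y_v(z)\le6\}=O(1/\epsilon)
\end{equation}
with an absolute constant. Moreover, if $y_v(z)>6$, then $y_{v'}(z)\le36/y_v(z)$ for all $v'\ne v$.

\subsection{Determinants on compact surfaces}
For a smooth conformal metric $h_1$ on $\oM$, with curvature $K_1$, put
$$
D(h_1)=\log\frac{{\det}^*\Delta_{h_1}}{\area(h_1)}.
$$
Polyakov's formula \cite{OPS} states that
\begin{equation}\label{pol}
D(e^{2w}h_1)=D(h_1)-\frac1{12\pi}\int_{\oM}\left(|\nabla w|^2+2K_1w\right)dA_1 .
\end{equation}
We use \eqref{pol} as the definition of the left-hand side when $w$ is only continuous with finite Dirichlet integral. Let $h_0$ be a conformal metric of constant curvature and area one. The theorem of Osgood, Phillips and Sarnak reads
\begin{equation}\label{ops}
D(h_1)\le D(h_0)+\frac{g-1}{3}\log\area(h_1),
\end{equation}
and it extends to these non-smooth metrics by approximation.

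For the unit sphere, $D=\frac12-4\zeta'(-1)-\log4\pi$. For a flat torus of modulus $\tau$ and any area, $D=\log(\I(\tau)|\eta(\tau)|^4)$. Modulo $\mathrm{PSL}_2(\ZZ)$, this function attains its maximum only at $\tau=\rho$ \cite{OPS}, where $|\eta(\rho)|^4=\sqrt3\,\Gamma(1/3)^6/(2\pi)^4$. For $g\ge2$, the quantity $D(h_0)$ is bounded above in terms of $g$ \cite{Wol}.

\subsection{The Selberg zeta function at $s=1$}
Fix a smooth rotation invariant conformal metric on the disc $\{y>6\}\cup\{\infty\}$ which equals $h$ for $y\le7$. Inserting it at every cusp gives a smooth metric $h_{\rm cap}$ on $\oM$. Put $E=2\zeta'(-1)-\frac14+\frac12\log2\pi$.

\begin{thm}[Finski]\label{finski}
There is a constant $c_0$, depending only on the chosen disc, such that for all $g$, $n$ and $M\in\Mod_{g,n}$,
$$
\log\frac{Z_M'(1)}{\vol(M)}=D(h_{\rm cap})+c_0n-(2g-2)E .
$$
\end{thm}

This is the compact perturbation theorem of \cite{Fin1,Fin2} for the trivial bundle, combined with the compatibility theorem of \cite{Fin2}. The relative form of the first goes back to Jorgenson and Lundelius \cite{JL}. The statements there concern Quillen norms. The areas in our formulation come from the $L^2$ norm on $H^0$, while the $L^2$ norm on $H^1$ is conformally invariant and cancels. For $n=0$ one recovers the formula of \cite{Sar87}.

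To compute constants we also use the evaluation of Freixas \cite{Fre} for the thrice punctured sphere,
\begin{equation}\label{gamma2}
Z'_{\Gamma(2)\backslash\HH}(1)=4\pi^{5/3}\,\Gamma_2(1/2)^{-8/3}=2^{19/9}\pi\,e^{4\zeta'(-1)} .
\end{equation}

\subsection{Lambda lengths}\label{seclambda}
An \emph{arc} is an unoriented geodesic of $M$, not necessarily simple, with both ends at cusps. If it lifts to the geodesic from $v$ to $v'$, its \emph{lambda length} is $\lambda=e^{\ell/2}$, where $\ell$ is the signed distance between the horocycles $y_v=1$ and $y_{v'}=1$. These horocycles have length $6$ in $M$. An ideal triangulation of $M$ has $N=3(2g-2+n)$ edges and $2N/3$ triangles. We use the following facts.

\begin{enumerate}
\item[(L1)] In an ideal triangle with lambda lengths $a,b,c$, the horocyclic segment opposite to $a$ has length $a/(bc)$ \cite{Pen}.

\item[(L2)] There is a \emph{Delaunay triangulation} \cite{Pen}, \cite[\S4]{Spr}. The lambda lengths of each of its triangles are the sides of a Euclidean triangle, and the two Euclidean angles $\theta_e,\theta_e'$ opposite to an edge $e$ satisfy $\cos\theta_e+\cos\theta_e'\ge0$.

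\item[(L3)] Suppose that a lift of an arc crosses $k\ge1$ edges. The triangles which it meets form a polygon with $2k+3$ edges, diagonals included. The lambda length of the arc is a sum of Laurent monomials in the lambda lengths of these edges. Each monomial has coefficient $1$, total degree $1$, and exponents in $\{-1,0,1\}$ \cite{Schi}. For $k=1$ this is Ptolemy's relation $\lambda=(ac+bd)/e$.
\end{enumerate}

\subsection{Subgroups of the modular group}\label{secmod}
Take a closed oriented surface glued from equilateral triangles, and remove the vertices. Mapping each triangle conformally onto a Farey triangle identifies the result with $\Gamma\backslash\HH$ for a subgroup $\Gamma\subset\mathrm{PSL}_2(\ZZ)$. The cusp widths are the degrees of the vertices. In the standard coordinate put
$$
\psi_\eta(z)=\log\left(y|\eta(z)|^4\right),\qquad\text{so that}\qquad\Delta\psi_\eta=1 .
$$
The metric $e^{2\psi_\eta}h=|\eta^4dz|^2$ is flat and invariant under the symmetries of the Farey tessellation. It is therefore a fixed multiple of the equilateral metric. For $M_L$ the index of $\Gamma$ is $6n$ and all widths equal $6$. Hence in that case $y_v=y/|cz+d|^2$ for $v=-d/c$.

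Let $\mathcal F_T$ be the part $y\le T$ of the standard fundamental domain of $\mathrm{PSL}_2(\ZZ)$, and let $\beta=1-\log4\pi-12\zeta'(-1)$. Then
\begin{equation}\label{kron}
\int_{\mathcal F_T}\psi_\eta\,dA=-\frac\pi3\log T+\frac{2\pi}3\beta+o(1).
\end{equation}
Indeed, the modular scattering coefficient is $\phi(s)=\frac{3}{\pi(s-1)}+\frac6\pi\beta+O(s-1)$. By Kronecker's limit formula the Eisenstein series is $\phi(s)-\frac3\pi\psi_\eta+O(s-1)$. Its integral over $\mathcal F_T$ is $T^{s-1}/(s-1)-\phi(s)T^{-s}/s$, and comparing constant terms at $s=1$ gives \eqref{kron}.

\section{A Polyakov formula with cusps}

Call a smooth function $\psi$ on $M$ \emph{admissible} if, at the $i$-th cusp,
$$
\psi=\log y-\frac{\pi y}3+b_i+O(e^{-\epsilon y})
$$
for some $\epsilon>0$, with the same bound for two derivatives of the error. If $e^{2\psi}h$ is smooth on $\oM$, then $\psi$ is admissible. Two admissible functions differ by a continuous function on $\oM$ with finite Dirichlet integral, so $D(e^{2\psi}h)$ is defined for all of them. Set
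$$
S(\psi)=\lim_{T\to\infty}\left[\int_{M_T}\left(|\nabla\psi|^2-2\psi\right)dA-\frac{2\pi^2}3nT\right]+4\pi\sum_ib_i .
$$
This is a form of the Liouville action with cusp corrections; compare \cite{PTT}. Integration by parts gives
\begin{equation}\label{S2}
S(\psi)=\lim_{T\to\infty}\left[\int_{M_T}\psi\,(\Delta\psi-2)\,dA-2\pi n\log T\right]+2\pi\sum_i(b_i-1).
\end{equation}

\begin{prop}\label{polcusp}
Let $c_1=\frac12-\frac13\log\frac{2\pi}3$. For every admissible $\psi$,
$$
\log\frac{Z_M'(1)}{\vol(M)}=D(e^{2\psi}h)+\frac{S(\psi)}{12\pi}+c_1n-(2g-2)E .
$$
\end{prop}

\begin{proof}
Let $\psi$ and $\psi+w$ be admissible. When we integrate $2\langle\nabla\psi,\nabla w\rangle$ by parts, the boundary term at a cusp $p$ tends to $-4\pi w(p)$. This cancels the change of $4\pi\sum b_i$, so
$$
S(\psi+w)-S(\psi)=\int_M\left(|\nabla w|^2+2w(\Delta\psi-1)\right)dA .
$$
The curvature form of $e^{2\psi}h$ is $(\Delta\psi-1)\,dA$. By \eqref{pol}, the sum $D(e^{2\psi}h)+S(\psi)/12\pi$ is therefore independent of $\psi$. For the metric $h_{\rm cap}$, the action $S(\psi)$ is a fixed multiple of $n$. Theorem \ref{finski} now gives the formula with some absolute constant $c_1$.

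To find $c_1$, take $\Gamma=\Gamma(2)$. Let $e^{2\psi}h$ be the unit sphere, with area form $d\sigma$ and with the cusps $p_1,p_2,p_3$ equally spaced on the equator. Write $\psi=\psi_\eta+w$. At each cusp, in the coordinate of width $6$,
$$
\psi_\eta=\log\frac y3-\frac{\pi y}9+o(1),\qquad w=-\frac{2\pi y}9+w_0+o(1),\qquad b_i=w_0-\log3 .
$$
Since $\Delta w\,dA=d\sigma$, we have $w=\frac23\sum_j\log d_j+\text{const}$, where $d_j$ is the chordal distance to $p_j$. The expansion $16e^{\pi iz}+\cdots$ of the modular lambda function gives $d_j\sim re^{-\pi y/3}$ with $r=16\sqrt3$. Thus $b_i=\log(\pi r/3)$ and $w_0=\log(\pi r)$. The spherical mean of $\log d_j$ is $\log2-\frac12$, so the spherical mean of $w$ is
$$
\overline w=w_0-\tfrac23\log(3r)+2\log2-1 .
$$
Green's formula gives
$$
\int_{M_T}\psi_\eta\,d\sigma-\int_{M_T}w\,dA=4\pi\left(\log\tfrac T3-1\right)-2\pi w_0+o(1),
$$
and \eqref{kron} gives $\int_{M_T}\psi_\eta\,dA=-2\pi\log\frac T3+4\pi\beta+o(1)$. As $(\Delta\psi-2)\,dA=d\sigma-dA$, formula \eqref{S2} yields
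$$
\frac{S(\psi)}{4\pi}=\overline w+w_0-\beta-3\log3-\frac52=3\log\frac\pi3+\frac{28}3\log2-\frac92+12\zeta'(-1).
$$
Finally, $D(e^{2\psi}h)+2E=-\log2$, and by \eqref{gamma2} the left-hand side of the asserted formula is $\frac{10}9\log2+4\zeta'(-1)$. Hence $3c_1=\frac32-\log\frac{2\pi}3$.
\end{proof}

On $M_L$ the function $\psi_\eta$ is admissible, with $b_i=0$. By \eqref{kron} and \eqref{S2} we have $S(\psi_\eta)=-2\pi(1+2\beta)n$. Since $c_1-\frac16(1+2\beta)=-\kappa$, it follows that
\begin{equation}\label{value}
Z_{M_L}'(1)=2\pi n\,\I(\tau)\,|\eta(\tau)|^4\,e^{-\kappa n}.
\end{equation}

\section{The determinant as a sum over arcs}

\subsection{A metric on the compactified surface}
Define
$$
G(r)=\int_1^\infty\left(1+\frac1t\right)e^{-rt}\,dt,\qquad F(y)=-2\sum_{m\ge1}G\left(\frac{\pi m^2}y\right),\qquad\psi_M=\sum_vF(y_v),
$$
where $v$ runs over all parabolic fixed points of $\Gamma$. Put $h_M=e^{2\psi_M}h$.

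\begin{lem}\label{metric}
The function $\psi_M$ is admissible, and all its $b_i$ equal one absolute constant. The ratio $\area(h_M)/\vol(M)$ lies between two positive absolute constants. If $M=M_L$, then $h_M$ is flat.
\end{lem}

\begin{proof}
In the variable $r=\pi m^2/y$ we have $y^2\partial_y^2=\partial_r\,r^2\partial_r$. Also $r^2G'(r)=-(2r+1)e^{-r}$. Therefore
\begin{equation}\label{DF}
\Delta F=2\sum_{m\ge1}\left(\frac{2\pi m^2}y-1\right)e^{-\pi m^2/y}=1+(2y\partial_y-1)\sum_{m\in\ZZ}e^{-\pi m^2/y}.
\end{equation}
By Poisson summation this is $1+O(y^{3/2}e^{-\pi y})$ as $y\to\infty$. Since $rG(r)$ is bounded and tends to $1$ as $r\to0$, we have $F(y)/y\to-\pi/3$. Integrating twice gives $F(y)=\log y-\pi y/3+b+O(e^{-3y})$, with derivatives.

As $y\to0$, the functions $(y\partial_y)^jF$ are $O(e^{-3/y})$. By \S\ref{secnot}, the series for $\psi_M$ converges with its derivatives and is bounded on $M_6$ by an absolute constant. In a cusp, the terms other than $F(y)$ have an exponentially small sum. This proves admissibility. The area bounds follow because $\psi_M<0$ and because $M_6$ has area $\vol(M)-n\ge\frac12\vol(M)$.

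Now let $M=M_L$, and let $\Theta(t)=\sum_{(c,d)\in\ZZ^2}e^{-\pi t|cz+d|^2/y}$. By \eqref{DF},
$$
\Delta\psi_M=1-2\Theta'(1)-\Theta(1).
$$
Differentiating $\Theta(t)=t^{-1}\Theta(1/t)$ at $t=1$ shows that $2\Theta'(1)+\Theta(1)=0$. So $\psi_M-\psi_\eta$ is bounded and harmonic, hence constant.
\end{proof}

\subsection{The exact formula}
Let $d(m)$ be the number of divisors of $m$, let $\sigma(m)$ be their sum, and let $\varphi$ be Euler's function. Define
$$
q(\mu)=\int_1^\infty\left(t+\frac1t\right)e^{-2\pi\mu t}\,dt,\qquad W(M)=\sum_{\text{arcs }\alpha}\ \sum_{m\ge1}d(m)\,q(m\lambda_\alpha),\qquad W_0=\sum_{\mu\ge1}\sigma(\mu)q(\mu).
$$
On $M_L$, exactly $6\varphi(\nu)$ oriented arcs of lambda length $\nu$ leave each cusp, for $\nu=1,2,\dots$. Since $\varphi*d=\sigma$, we have $W(M_L)=3nW_0$.

\begin{thm}\label{exact}
For every $M\in\Mod_{g,n}$,
$$
\log\frac{Z_M'(1)}{\vol(M)}=D(h_M)-\frac83\big(W(M)-3nW_0\big)-\kappa n-(2g-2)E .
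$$
\end{thm}

\begin{proof}
Write $F_v=F(y_v)$, and insert into \eqref{S2} the expansion
$$
\psi_M(\Delta\psi_M-2)=\sum_vF_v(\Delta F_v-2)+\sum_{v\ne v'}F_v\,\Delta F_{v'} .
$$
By unfolding, the first sum integrates over $M_T$ to $6n\int_0^TF(\Delta F-2)\,y^{-2}dy+o(1)$. Together with the remaining terms of \eqref{S2} it contributes $c_2n$, where $c_2$ is absolute.

The second sum converges absolutely, and the sum of the absolute values is bounded on $M$. Its integral unfolds to the sum over oriented arcs of $\int_\HH F_v\,\Delta F_{v'}\,dA$. For an arc of lambda length $\lambda$ we may take $y_v=y$ and $y_{v'}=y/(\lambda^2|z|^2)$. Let $m,m'\ge1$ and $\mu=mm'\lambda$. Integrating first in $x$ and then in $y$,
$$
\int_\HH\exp\left(-\frac{\pi m^2t}{y_v}-\frac{\pi m'^2u}{y_{v'}}\right)dA=\frac{e^{-2\pi\mu\sqrt{tu}}}{\mu\sqrt{tu}} .
$$
Applying $-2\partial_u-1$ at $u=1$ gives $2\pi e^{-2\pi\mu\sqrt t}$. Integrating this against $(1+1/t)\,dt$ over $t\ge1$ gives $4\pi q(\mu)$. By the definition of $F$ and \eqref{DF},
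$$
\int_\HH F_v\,\Delta F_{v'}\,dA=-16\pi\sum_{m,m'\ge1}q(mm'\lambda).
$$
Each arc has two orientations, so $S(\psi_M)=c_2n-32\pi W(M)$.

Proposition \ref{polcusp} now gives the stated formula up to an absolute multiple of $n$. For $M=M_L$ the formula holds by \eqref{value} and Lemma \ref{metric}, so this multiple is zero.
\end{proof}

\section{A sharp lower bound for the sum over arcs}

Fix a Delaunay triangulation of $M$, and put $x_e=1/\lambda_e$. Call an edge \emph{long} if $x_e<3/4$, and let $P$ be the number of long edges. Put $u_e=x_e-1$ and $v_e=\log x_e$ if $e$ is not long, and $u_e=v_e=0$ if $e$ is long. Finally, let
$$
U_+=\sum_{u_e>0}u_e^2,\qquad U_-=\sum_{u_e<0}u_e^2,\qquad R=U_++\tfrac43U_- .
$$
The purpose of this section is to prove the following.

\begin{prop}\label{arcs}
There is an absolute constant $c_3>0$ such that
$$
W(M)-NW_0\ge c_3\left(10^{-4}(R+P)-7|g-1|\right).
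$$
\end{prop}

\subsection{The constraint from the horocycles}
By (L1), a triangle with lambda lengths $1/x$, $1/y$, $1/z$ contains horocyclic segments of total length
$$
H(x,y,z)=\frac{yz}x+\frac{zx}y+\frac{xy}z .
$$
Let $r(x)=\frac83(x-1)^2$ for $x\ge1$, and $r(x)=\frac{16}9(x-1)^2$ for $x\le1$.

\begin{lem}\label{tri}
If $x,y,z\ge3/4$, then $H(x,y,z)\le x+y+z+r(x)+r(y)+r(z)$.
\end{lem}

\begin{proof}
Assume $x\ge y\ge z$, and put $m=(x+y)/2$ and $t=(x-y)/2$. Then
\begin{equation}\label{Hid}
H-x-y-z=\frac{(m-z)^2}z+t^2\left(\frac{4z}{xy}-\frac1z\right)\le\frac43(m-z)^2+\frac{3t^2}x .
\end{equation}
If $x<27/32$, the right-hand side is at most $\frac43(\frac3{32})^2+4(\frac3{64})^2$, which is less than $\frac{16}9(\frac5{32})^2\le r(x)$.

Let $x\ge27/32$. The function $r$ is $C^1$ and $r''\ge32/9\ge3/x$, so $r(x)+r(y)\ge2r(m)+3t^2/x$. It remains to show that $\frac43(m-z)^2\le2r(m)+r(z)$. This is clear if $m$ and $z$ lie on the same side of $1$. If $z\le1\le m$, then the Cauchy-Schwarz inequality gives
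$$
(m-z)^2\le\left(\tfrac3{16}+\tfrac9{16}\right)\left(\tfrac{16}3(m-1)^2+\tfrac{16}9(1-z)^2\right)=\tfrac34\big(2r(m)+r(z)\big),
$$
as required.
\end{proof}

\begin{lem}\label{constraint}
We have $\ \sum_eu_e+\frac83U_++\frac{16}9U_--\frac5{36}P\ge6(1-g)$.
\end{lem}

\begin{proof}
For positive $x,y,z$ and angles with $\theta_1+\theta_2+\theta_3=\pi$, Wolstenholme's inequality states that
\begin{equation}\label{wol}
2x\cos\theta_1+2y\cos\theta_2+2z\cos\theta_3\le H(x,y,z).
\end{equation}
It follows from $|X_1+X_2+X_3|^2\ge0$, for plane vectors with squared lengths $yz/x$, $zx/y$, $xy/z$ and mutual angles $\pi-\theta_i$. By the law of cosines, equality holds when the $\theta_i$ are the angles opposite to the sides $1/x,1/y,1/z$ of a Euclidean triangle.

Put $\bar x_e=\max(x_e,3/4)$. The horocycles have total length $6n$. Using the equality case of \eqref{wol}, then (L2), and then \eqref{wol}, we get
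$$
6n=\sum_e2x_e(\cos\theta_e+\cos\theta_e')\le\sum_e2\bar x_e(\cos\theta_e+\cos\theta_e')\le\sum_{\text{triangles}}H(\bar x,\bar y,\bar z).
$$
By Lemma \ref{tri}, $\sum_e\big(\bar x_e-1+r(\bar x_e)\big)\ge3n-N=6(1-g)$. A long edge contributes $-\frac14+\frac19=-\frac5{36}$ to this sum.
\end{proof}

\subsection{The contribution of the edges}
With $\xi=2\pi\mu$, put
$$
p(\mu)=-\mu q'(\mu)=2e^{-\xi}\left(1+\xi^{-1}+\xi^{-2}\right).
$$
As $p$ is decreasing, $q$ is a convex function of $\log\mu$. For $t=1+s\ge1$ we have $t+1/t=2+s^2/(1+s)$, and $s^2/(1+s)$ is bounded above both by $s^2$ and by $s^2-s^3+s^4$. Hence
\begin{equation}\label{qb}
\frac{2e^{-\xi}}\xi\le q(\mu)\le\frac{p(\mu)}\xi,\qquad q(\mu)\le2e^{-\xi}\left(\xi^{-1}+\xi^{-3}-3\xi^{-4}+12\xi^{-5}\right).
\end{equation}
Substituting $\xi=2\pi$, $8\pi/3$ and $4\pi$ gives
\begin{equation}\label{num}
\frac{q(1)}{p(1)}<0.1372,\qquad\frac{q(4/3)}{p(1)}>0.0124,\qquad\frac{p(2)}{p(1)}<0.0018 .
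\end{equation}
Moreover, $p(\mu)/p(1)\le e^{-2\pi(\mu-1)}$ for $\mu\ge1$.

\begin{lem}\label{edges}
We have $\ \displaystyle\sum_e\frac{q(\lambda_e)-q(1)}{p(1)}\ge6(1-g)+0.063\,R+0.00168\,P$.
\end{lem}

\begin{proof}
Let $f(x)=(q(1/x)-q(1))/p(1)$, so that $f(1)=0$ and $f'(1)=1$. With $\xi=2\pi/x$, one computes
$$
f''(x)=\frac{e^{-\xi}(\xi^3+\xi+1)}{2\pi^2p(1)},\qquad f''(1)=\frac{8\pi^3+2\pi+1}{4\pi^2+2\pi+1}>5.46 .
$$
The derivative of $e^{-\xi}(\xi^3+\xi+1)$ is $-\xi e^{-\xi}(\xi^2-3\xi+1)$, which vanishes at $\xi_\pm=(3\pm\sqrt5)/2$. So this function decreases for $\xi\ge\xi_+$. For $0<\xi\le\xi_+$ it exceeds $e^{-\xi_-}>0.68$, while its value at $2\pi$ is less than $0.48$. Therefore $f''>5.46$ on $[1,\infty)$, and $f''$ increases on $(0,1]$. We obtain three bounds.
\begin{itemize}
\item For $u\ge0$ we have $f(1+u)\ge u+2.73u^2$.
\item On $[-\frac14,0)$ the ratio $(f(1+u)-u)/u^2$ increases. By \eqref{num}, its value at $-\frac14$ exceeds $16(0.25+0.0124-0.1372)>2$. So $f(1+u)\ge u+2u^2$ on this interval.
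\item For all $x>0$ we have $f(x)>-0.1372$.
\end{itemize}
Thus $\sum_ef(x_e)\ge\sum_eu_e+2.73U_++2U_--0.1372P$. Now apply Lemma \ref{constraint}.
\end{proof}

\subsection{The remaining terms}
For $u\ge0$ we have $u-\frac12u^2\le\log(1+u)\le u$. For $-\frac14\le u\le0$ we have $\log(1+u)\ge u-\frac23u^2$ and $\log^2(1+u)\le\frac43u^2$. Together with Lemma \ref{constraint}, this gives
\begin{equation}\label{vb}
\sum_ev_e^2\le R,\qquad\sum_ev_e\ge6(1-g)-\tfrac{19}6R+\tfrac5{36}P .
\end{equation}

The lift of the triangulation to $\HH$ is combinatorially the Farey tessellation. Its orientation preserving automorphism group $\mathrm{PSL}_2(\ZZ)$ acts simply transitively on oriented edges, and freely on ordered pairs of distinct vertices. Define the \emph{type} of an oriented arc to be the orbit of its pair of endpoints. The types are represented by the pairs $(\infty,a/\nu)$, with $a$ a unit modulo $\nu$. So there are $\varphi(\nu)$ types with denominator $\nu$. An arc of such a type crosses $k\le\nu-1$ edges. Its expansion (L3) has exactly $\nu$ monomials, as one sees by setting all lambda lengths equal to $1$.

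Fix a type with $k\ge1$. For an oriented arc $\alpha$ of this type, let $e_1,\dots,e_{2k+3}$ be the edges of its polygon. For each $i$, the map $\alpha\mapsto e_i$ covers every edge of $M$ exactly twice. Let $\mathbf v=(v_{e_i})_i$, and let $P_\alpha$ be the number of $i$ for which $e_i$ is long. Let $\mathbf a_1,\dots,\mathbf a_\nu$ be the exponent vectors in (L3), and let $\mathbf a$ be their mean. The entries of $\mathbf a$ have sum $1$.

\begin{lem}\label{tail}
Let $m\ge1$, $\mu=m\nu$ and $C\ge(2k+3)/2$. Put $K=\frac1{2\pi\mu}+\frac{|\mathbf a|^2}{4C}$. Then
$$
\frac{q(m\lambda_\alpha)-q(\mu)}{p(\mu)}\ge\mathbf a\cdot\mathbf v-C|\mathbf v|^2-KP_\alpha .
$$
\end{lem}

\begin{proof}
If $P_\alpha=0$, then $\lambda_\alpha/\nu$ is the mean of the numbers $e^{-\mathbf a_j\cdot\mathbf v}$, and $(\mathbf a_j\cdot\mathbf v)^2\le(2k+3)|\mathbf v|^2$. Hoeffding's lemma gives
$$
\log(\lambda_\alpha/\nu)\le-\mathbf a\cdot\mathbf v+\tfrac12(2k+3)|\mathbf v|^2 .
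$$
By convexity, $q(m\lambda_\alpha)-q(\mu)\ge-p(\mu)\log(\lambda_\alpha/\nu)$, and the claim follows.

If $P_\alpha\ge1$, the right-hand side is at most $|\mathbf a|^2/4C-K=-1/(2\pi\mu)$. The left-hand side is at least $-q(\mu)/p(\mu)$, which is at least $-1/(2\pi\mu)$ by \eqref{qb}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arcs}]
For a type with denominator $\nu$ and an integer $m\ge1$, put $\mu=m\nu$ and
$$
X=\frac12\sum_\alpha\frac{q(m\lambda_\alpha)-q(\mu)}{p(\mu)},
$$
where the sum is over the $2N$ oriented arcs of that type. Then $W(M)-NW_0=\sum d(m)p(\mu)X$, summed over all types and all $m$. For a given $\mu$ the weights $d(m)$ add up to $\sigma(\mu)$. The term $\mu=1$ was bounded in Lemma \ref{edges}.

For $k\ge1$, Lemma \ref{tail} and \eqref{vb} give
\begin{equation}\label{X1}
X\ge6(1-g)-\left(\tfrac{19}6+(2k+3)C\right)R-\left((2k+3)K-\tfrac5{36}\right)P .
\end{equation}
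For the type of the edges themselves, $(q(m\lambda_e)-q(m))/p(m)$ is at least $v_e$ if $e$ is not long, and at least $-1/(2\pi m)$ if $e$ is long. So in this case
\begin{equation}\label{X0}
X\ge6(1-g)-\tfrac{19}6R-\left(\tfrac1{2\pi\mu}-\tfrac5{36}\right)P .
\end{equation}

Let $\mu=2$. The edges occur with $m=2$ and weight $2$. The only other term has $k=m=1$, and there $|\mathbf a|^2=2$ by Ptolemy's relation. Take $C=4$, so that $K=\frac1{4\pi}+\frac18$. Since $\frac7{4\pi}+\frac58-\frac5{12}<0.77$, adding \eqref{X1} to twice \eqref{X0} gives
$$
\sum_{\mu=2}d(m)X\ge18(1-g)-29.5\,R-0.77\,P .
$$

Let $\mu\ge3$. Then $|\mathbf a|^2\le2k+3\le2\mu+1$. Take $C=2\mu+1$, so that $K<\frac13$. In all cases,
$$
X\ge6(1-g)-\left((2\mu+1)^2+4\right)R-\tfrac13(2\mu+1)P .
$$
We have $\sigma(\mu)\le\mu^2$, and
$$
\sum_{\mu\ge3}\mu^2e^{-2\pi(\mu-1)}\left((2\mu+1)^2+4\right)<0.002,\qquad\sum_{\mu\ge3}\mu^2e^{-2\pi(\mu-1)}\,\frac{2\mu+1}3<0.0001 .
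$$
Adding all contributions and using \eqref{num},
\begin{align*}
\frac{W(M)-NW_0}{p(1)}\ge-7|g-1|&+(0.063-0.0018\cdot29.5-0.002)\,R\\
&+(0.00168-0.0018\cdot0.77-0.0001)\,P .
\end{align*}
Both coefficients exceed $10^{-4}$. This proves the proposition with $c_3=p(1)$.
\end{proof}

\section{Extremal surfaces}

\subsection{Genus one}

\begin{proof}[Proof of Theorem \ref{A}]
Here $N=3n$ and $\vol(M)=2\pi n$. Theorem \ref{exact}, inequality \eqref{ops} and Proposition \ref{arcs} give
$$
\log\frac{Z_M'(1)}{2\pi n}\le\log\left(\I(\tau)|\eta(\tau)|^4\right)-\kappa n-\frac83\,10^{-4}c_3\,(R+P).
$$
This proves the inequality. By \eqref{value}, equality holds for every $M_L$.

Conversely, equality forces $R=P=0$, so $\lambda_e=1$ for every edge. Adjacent ideal triangles are then mirror images of each other. Hence $M$ is conformally a surface glued from equilateral triangles, with the vertices removed. By (L1) every corner carries a horocyclic segment of length $1$, so every vertex has degree $6$. Thus $\oM$ is a flat torus whose universal cover is the standard triangular tiling, and $M=M_L$.
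\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Inequality \eqref{max} follows from Theorem \ref{A} on maximizing over $\tau$. Equality holds exactly when $M=M_L$ and $\CC/L$ is hexagonal. This means that $L=\alpha\Lambda$ with $\alpha\in\Lambda$, that is, $L$ is an ideal.

A conformal map $M_L\to M_{L'}$ lifts to a map $z\mapsto az+b$ which preserves $\Lambda$. So $a$ is a unit and $L'=aL$. Distinct ideals therefore give distinct points of $\Mod_{1,n}$. In the same way, two distinct ideals give isometric surfaces exactly when they are complex conjugate. The number of ideals of norm $n$ is $\sum_{d\mid n}\left(\frac{-3}d\right)$, which proves (a).

For (b), let $m=\lceil\sqrt n\,\rceil$, $j=\lceil\sqrt{m^2-n}\,\rceil$ and $r=j^2-(m^2-n)$. Then $j$ and $r$ are $O(n^{1/4})$. Let $L_n$ be the lattice spanned by
$$
(m+j)+\rho\qquad\text{and}\qquad-r+(m-j)\rho .
$$
Its index in $\Lambda$ is $m^2-j^2+r=n$, and its modulus is $\tau=\rho+O(n^{-1/4})$. Since $\rho$ is a critical point of $\I(\tau)|\eta(\tau)|^4$, statement (b) follows from \eqref{value}.
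\end{proof}

\subsection{Arbitrary genus}

\begin{proof}[Proof of Theorem \ref{C}]
\emph{The upper bound.} By \eqref{ops} and Lemma \ref{metric}, we have $D(h_M)\le\frac{g-1}3\log n+O_g(1)$. Also $\log\vol(M)=\log n+O_g(1)$ and $N=3n+O_g(1)$. Theorem \ref{exact} and Proposition \ref{arcs} give \eqref{upper} with $R+P$ in place of $\dft(M)$.

By \eqref{vb}, $\sum_e\min(1,\log^2\lambda_e)\le R+P$. Suppose that $|\log\lambda_e|<1/25$ for all edges of all triangles at a given cusp. By (L1), the horocyclic segments at that cusp have lengths between $e^{-3/25}>6/7$ and $e^{3/25}<6/5$. Their sum is $6$, so the degree of the cusp is $6$. Each edge which violates the assumption affects at most four cusps. Hence $\dft(M)=O(R+P)$ with an absolute constant, and \eqref{upper} follows.

\emph{Construction of nearly extremal surfaces.} For $g=1$, the lower bound in \eqref{rate} is contained in Theorem \ref{B}(b). Let $g\ne1$ and let $n$ be large. We construct a surface of genus $g$ glued from unit equilateral triangles and having $n$ vertices. We use the lattices $L_m$ from the previous proof, whose shapes converge as $m\to\infty$.
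\begin{itemize}
\item For $g=0$ and $n=2m+2$, take the quotient of $\CC/2L_m$ by $z\mapsto-z$. It has four vertices of degree $3$.
\item For $g\ge2$ and $n=2m-(2g-2)$, take a double cover of $\CC/L_m$ branched over $2g-2$ vertices whose mutual distances are comparable to $\sqrt m$. It has $2g-2$ vertices of degree $12$.
\item For odd $n$, choose an odd integer $\ell=\epsilon\sqrt n+O(1)$, where $\epsilon=\epsilon(g)>0$ is small. Take the surface just constructed with $n-\ell^2$ vertices. Slit it along a straight path of $\ell$ edges, at distance at least $\ell$ from the cone points. Into the slit sew the disc formed by two equilateral triangles of side $\ell$ glued along two of their sides. This adds $2\ell^2$ unit triangles, hence $\ell^2$ vertices, and it creates vertices of degrees $2$, $8$ and $8$.
\end{itemize}
All other vertices have degree $6$. After lengths are divided by $\sqrt n$, these flat cone surfaces have bounded area, and the distances between cone points and the lengths of geodesic loops are bounded below.

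\emph{The lower bound.} Let $M$ be the complement of the vertices, as in \S\ref{secmod}. At a cusp of degree $d$, in the coordinate of width $6$, we have $\psi_\eta=\log y-\frac{\pi d}{18}y+O(1)$. Fix a smooth function $\chi$ which equals $0$ for $y\le6$ and $1$ for $y\ge7$. Let $\psi$ be obtained from $\psi_\eta$ by adding $\chi(y)\frac{\pi(d-6)}{18}y$ at each of the $O_g(1)$ cusps with $d\ne6$. Then $e^{2\psi}h$ is smooth on $\oM$.

The surface $M$ consists of $6n+O_g(1)$ copies of the modular fundamental domain, and the modifications are taken from a finite list. So \eqref{kron} and \eqref{S2} give $S(\psi)=-2\pi(1+2\beta)n+O_g(1)$. By Proposition \ref{polcusp},
$$
\log Z_M'(1)=-\kappa n+D(e^{2\psi}h)+\log n+O_g(1).
$$

It remains to show that $D(e^{2\psi}h)=O_g(\log n)$. In the rescaled flat surface, smooth each cone point by a fixed radial conformal change on a disc of fixed radius. The resulting metrics $h_1$ have bounded area, injectivity radius bounded below, and curvature bounded with all derivatives. They form a precompact family up to diffeomorphism, so $D(h_1)=O_g(1)$.

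Write $e^{2\psi}h=e^{2w}h_1$. Outside the discs, $w$ is the constant $\frac12\log n+O(1)$. Inside a disc, with conformal coordinate $\omega$, the metric $e^{2\psi}h$ is the same cone smoothed at the scale $|\omega|\asymp\epsilon_n=n^{-3/d}$. There $|\nabla w|=O(1/\max(|\omega|,\epsilon_n))$. Hence both $\sup|w|$ and $\int|\nabla w|^2$ are $O_g(\log n)$. Polyakov's formula \eqref{pol} gives $D(e^{2\psi}h)=O_g(\log n)$, which proves \eqref{rate}. The last assertion of the theorem follows by comparing \eqref{upper} with \eqref{rate}.
\end{proof}

\end{document}
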